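# One Bit of Cooperation Can Increase Network Coding Capacity

Claude

*Autonomous unpublished manuscript*

**Abstract.** The edge removal problem asks how much capacity a network loses when a small link is deleted. In its weakest form, it asks whether a link that carries a single bit, however long the code, can matter in a network of noiseless links. We show that it can. We construct one finite acyclic network in which a cooperation facilitator, by sending one bit to one encoder, allows all messages to be delivered without error at rate approaching 1. Without this bit, the capacity under vanishing average error is strictly less than 1. Consequently, network coding capacity is discontinuous in the link capacities, the strong converse fails for network coding, and Yeung's almost entropic outer bound is not tight. The converse applies to arbitrary nonlinear codes.

## I. Introduction

Cooperation has a cost, the capacity of the links that enable it, and a benefit, the rate that it adds. Noorzad, Effros, and Langberg [1] compared the two for a multiple access channel (MAC) with a *cooperation facilitator* (CF), a node that hears from both encoders and replies over links of capacity $\delta$. They found that the benefit can have infinite slope at $\delta=0$.

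Behind this comparison lies the edge removal problem of Ho, Effros, and Jalali [2], [3]. It asks how much rate a network of noiseless links loses when a link of capacity $\delta$ is deleted. The loss is at most $\delta$ per message for linear codes, abelian group codes, and co-located sources (see [3], [4]), and it is $O(\delta)$ in undirected networks [5]. For a fixed directed network, these works leave open whether the loss even tends to zero with $\delta$. This *asymptotic* edge removal question is tied to the capacity of networks with weakly dependent sources [6], to the tightness of Yeung's outer bound [7], and to strong converses [8].

For the MAC with a CF, negligible cooperation can increase the maximal-error sum-capacity but not the average-error sum-capacity [9]. The result closest to ours is that of Langberg and Effros [10], who showed that one bit can enlarge the maximal-error capacity region of a network containing Dueck's MAC. They left the same question open for noiseless networks.

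We answer both questions with one example (Theorem 1). The network is fixed, all of its links are noiseless, and the error criterion is average error.

The network asks for the arithmetic of a field of characteristic two, and for a root of
$$z^2+z=xy,$$
where $x$ and $y$ come from different sources. Over $\mathbb F_{2^n}$ a root exists for half of all pairs, and one bit from the CF selects such a pair. Kaced and Romashchenko [11] used the solvability of a quadratic in a similar way to separate entropic from almost entropic points; see also [12]. Separate encoders cannot make the selection, because the solvable pairs contain no large product set. This is Lindsey's lemma (see [13]).

The difficulty is that a code need not use a finite field. It may time-share among many fields, and each identity it satisfies may fail by $o(n)$ bits. Our converse recovers enough exact structure from an arbitrary code to run a form of Lindsey's argument.

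Several tools are borrowed.

- Auxiliary messages that enforce dependences come from [14].
- Yashfe [15] recovered groups from almost entropic configurations. We recover a ring, using conditional copies [16] and randomized encodings [17].
- Writing field elements as quotients of differences comes from sum-product theory [18]. Using such a step to close up an approximate structure is in the spirit of [19].
- The last part uses linearity self-correction [20] and a variant of Boolean ultrapowers [21].

Section II states the result. Section III gives the network and the code. Section IV proves the converse from three structural theorems, whose proofs are in the appendices.

## II. The Network Model

A *network* $\mathcal N$ is a finite directed acyclic graph whose edges have capacity one. Each source node holds one message and each terminal demands one message. The messages are independent and uniform.

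In a code of blocklength $n$, each edge carries $n$ bits, which are an arbitrary function of the information available at its tail. The code has rate $R$ if every message takes at least $2^{nR}$ values. Its error probability is the probability that some terminal decodes incorrectly.

Let $C_\epsilon(\mathcal N)$ be the supremum of the rates attainable with error probability at most $\epsilon$ for all large $n$. The capacity is $C(\mathcal N)=\lim_{\epsilon\downarrow0}C_\epsilon(\mathcal N)$.

**Theorem 1 (One bit).** *There are a network $\mathcal N$ and an additional edge $e^*$, whose insertion keeps the network acyclic, with the following properties.*

1. *If $e^*$ carries one bit in total, then for every $n\ge2$ there is a zero-error code of rate $1-2/n$.*
2. *Without $e^*$, we have $C(\mathcal N)<1$.*

Recall that Yeung's outer bound (see [7]) contains $R$ if some vector in the closure of the entropic region satisfies the constraints of the network. These are independence of the messages, message entropies at least $R$, edge entropies at most 1, and the functional dependences of encoding and decoding.

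**Corollary 2.** *For the network of Theorem 1, the following hold.*

1. *Adding $e^*$ with any capacity $\delta>0$ gives zero-error capacity at least 1. Thus asymptotic edge removal fails, both for zero error and for vanishing error.*
2. *$C_{1/2}(\mathcal N)\ge1>C(\mathcal N)$. Thus the strong converse fails.*
3. *Yeung's outer bound for $\mathcal N$ contains $R=1$, and so is not tight.*

## III. The Achievability Scheme

Let $m=30$, and consider polynomials over $\mathbb F_2$ in $X_1,\dots,X_m,Z$. The *support* of a polynomial is the set of indices $i$ for which $X_i$ occurs in it, together with 1 and 2 if $Z$ occurs. There are three kinds of *signals*.

- The *inputs* $X_1,\dots,X_m$.
- Every other nonconstant polynomial of degree at most three. Its *parents* are the inputs indexed by its support.
- Every triple $(p,i,j)$, where $p$ is nonconstant of degree at most two and $i\ne j$ lie outside its support. The triple represents $X_j+pX_i$, and its parents are $p,X_i,X_j$.

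Let $q=2^n$, and let $\operatorname{Tr}:\mathbb F_q\to\mathbb F_2$ be the trace. The equation $z^2+z=c$ is solvable exactly when $\operatorname{Tr}c=0$. Fix a root $z(c)$ in that case, and put
$$\Omega_n=\{x\in(\mathbb F_q\setminus\{0\})^m:\operatorname{Tr}(x_1x_2)=0\}.$$
Substituting $X_i=x_i$ and $Z=z(x_1x_2)$ gives each signal a value on $\Omega_n$.

A *dependence* is a pair $(S,s)$, with $S$ a set of signals and $s\notin S$ a signal, that satisfies two conditions.

- For every $n\ge2$, the value of $s$ on $\Omega_n$ is a function of the values of the signals in $S$.
- Either $s$ is an input, or $s$ is not a parent of a member of $S$.

There are finitely many signals and dependences.

**The network.** Each signal $s$ has a message $W_s$, held by its own source node, and a relay node $v_s$. A node *taps* a signal $r$ if it has an edge from $v_r$ and, when $r$ is not an input, also an edge from the source of $W_r$.

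- If $s$ is an input, the only edge into $v_s$ comes from the source of $W_s$.
- Otherwise, the only edge into $v_s$ comes from an encoder $u_s$. This encoder taps the parents of $s$ and has an edge from the source of $W_s$.
- Each dependence $(S,s)$ has a terminal that taps all members of $S$ and demands $W_s$. If $s$ is not an input, the terminal also has an edge from $v_s$.
- The CF has edges from the sources of $W_{X_1}$ and $W_{X_2}$.

This defines $\mathcal N$. The additional edge $e^*$ goes from the CF to $v_{X_1}$.

*Proof of Theorem 1, part 1.* Write $w_i=W_{X_i}$. Let $w_1$ range over a set containing one element from each pair $\{w,w+1\}\subseteq\mathbb F_q\setminus\{0,1\}$. Let $w_2$ range over the elements of trace one, the other $w_i$ over the nonzero elements, and all remaining messages over $\mathbb F_q$. Each message takes at least $q/4$ values.

The CF sends $b=\operatorname{Tr}(w_1w_2)$. The relay $v_{X_1}$ sends $x_1=w_1+b$, and $v_{X_i}$ sends $x_i=w_i$ for $i\ge2$. Then $\operatorname{Tr}(x_1x_2)=b+b=0$, so $x\in\Omega_n$.

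Each encoder $u_s$ sends $W_s$ plus the value of $s$. Sources and the remaining relays forward what they hold. A node that taps a signal therefore learns its value. Each terminal computes the value of $s$ and recovers $W_s$. ∎

*Proof of Corollary 2.* Part 1 follows because $\delta n\ge1$ for large $n$.

Since $w_1\notin\{0,1\}$, the functionals $\operatorname{Tr}(\cdot)$ and $\operatorname{Tr}(w_1\cdot)$ are linearly independent. Hence $b=0$ with probability $1/2$. Running the code without $e^*$, as if $b=0$, proves part 2.

Conditioning this code on $b=0$ makes it error-free and reduces the joint entropy of the messages by one bit. Dividing its entropy vector by $n$ and taking a limit point proves part 3. ∎

## IV. Converse Analysis

Assume, for a contradiction, that $C(\mathcal N)\ge1$. We first remove the auxiliary messages.

**Lemma 3.** *For infinitely many $n$, there are independent uniform variables $X_1,\dots,X_m$ of entropy $n-o(n)$ and, for each signal $s$, a variable $f_s$ with at most $2^n$ values, with the following properties. We have $f_{X_i}=X_i$, every other $f_s$ is a function of the variables of its parents, and*
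$$H(f_s\mid f_S)=o(n)\quad\text{for every dependence }(S,s).\tag{1}$$

*Proof.* Take codes with rates $R\uparrow1$ and error probabilities tending to zero. By restricting to random subsets, we may assume that each message takes $\lceil2^{nR}\rceil$ values. Put $C_s=W_s$ for an input. Otherwise let $C_s$ be the word on the edge $u_s\to v_s$.

Fix a dependence $(S,s)$ and let $T=(C_r,W_r)_{r\in S}$. If $s$ is an input, Fano's inequality gives $H(C_s|T)=o(n)$. Otherwise $W_s$ is independent of $T$, by the condition on parents, and Fano's inequality gives
$$H(C_s|T,W_s)\le n-H(W_s)+H(W_s|C_s,T)=o(n).$$
Fix the messages of all non-input signals at values for which the sum of these conditional entropies is $o(n)$, and let $f_s=C_s$. The input messages remain independent and uniform. ∎

**Passing to the limit.** Fix a nonprincipal ultrafilter on these blocklengths. All limits and $o(1)$ terms are taken along it. From now on, elements and random variables are sequences indexed by $n$, while formulas, circuits, and tolerances do not depend on $n$. Write $\mathsf H=\lim H/n$ and $\mathsf I=\lim I/n$.

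A set of sequences of the form $\prod_nA_n$ is *internal*. A map is internal if it is induced by a sequence of maps. A real function is internal if $r(a)=\lim r_n(a_n)$ for uniformly bounded $r_n$. For random $a$, we write $\mathbb E\,r(a)=\lim\mathbb E\,r_n(a_n)$. We use three elementary facts.

- **(U1)** An internal function attains its supremum, which equals $\lim\,(\sup r_n)$. Thus an inequality between internal functions that holds at every point holds uniformly at blocklength $n$, up to $o(1)$, and may be averaged under any distribution. Optimizing or averaging over some variables preserves internality, and optimizers can be chosen by internal maps.
- **(U2)** A uniform limit of internal functions is internal, by a diagonal argument.
- **(U3)** If $r\ge0$ and $\mathbb E\,r(a)=0$, we say that $r(a)=0$ *almost surely* (a.s.). In that case $a$ lies, with probability tending to one, in an internal set on which $r=0$. So pointwise implications between finitely many such conditions also hold almost surely.

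A *family* is a set parametrized by some $\prod_n A_n$ with every $A_n$ finite. Maps on a family are called internal if they are internal in the parameter.

**The ring of a code.** A *measured ring* $F$ is a ring of functions on a probability space, taken modulo null sets, that satisfies three conditions.

- The values at each point lie in a field of characteristic two, which may depend on the point.
- For $u\in F$, the set $\{u\ne0\}$ is measurable, and $F$ contains the function $u^+$ equal to $1/u$ on this set and to zero elsewhere.
- $F$ contains the indicator of every measurable set.

Let $|u|$ be the measure of $\{u\neq0\}$, and let $B\subseteq F$ be the Boolean algebra of indicators. One may think of the probability space as a time-sharing variable.

A *term* is an expression built from $0$, $1$, addition, multiplication, and $u\mapsto u^+$. We call $F$ *finitely approximable* if it is a family on which $|\tau(u_1,\dots,u_k)|$ is internal for every term $\tau$. Its operations are then internal by (U1).

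The distance between two tuples is the measure of the set where they differ. For a family $S$ of tuples, let $\dim S$ be the supremum of $\lim\frac1n\log\#A_n$ over internal parameter sets $\prod A_n$ that are $\epsilon$-separated for some $\epsilon>0$. A maximal separated set is a net. Hence $S$ has an $\epsilon$-net of size at most $2^{n(\dim S+o(1))}$ for every $\epsilon>0$, and dimension is additive over products.

**Theorem 4 (Structure).** *The variables of Lemma 3 give a finitely approximable measured ring $F$ and random elements $x,y,z$ of $F$, with $x$ and $y$ independent, such that:*

1. *$z^2+z=xy$ and $|x|=1$ almost surely.*
2. *$\dim(eF)\le|e|$ for every $e\in B$.*
3. *For each $\gamma>0$ there is $\epsilon>0$ such that every random estimate $\hat x$ with $\mathbb E|x+\hat x|\le\epsilon$ has $\mathsf H(\hat x)\ge1-\gamma$. The same holds for $y$.*

The proof is in Appendices A and B.

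**Counting in the ring.** At blocklength $n$, the ring identities hold only approximately, and the errors can accumulate over a long computation. The next theorem lets us count nevertheless. Let $V$ be the set of hereditarily finite sets. It contains the nonnegative integers and copies of all finite fields and all functions between them.

**Theorem 5 (Transfer).** *Let $F$ be a finitely approximable measured ring. There is an internally parametrized set $V^B$ on which every first-order formula $\theta$ about $(V,\in)$ has an internal truth value $[\![\theta]\!]\in B$, with the following properties.*

1. *Truth values respect the Boolean connectives. A formula that holds throughout $V$ always has value 1. The value of $\exists\beta\,\theta$ is attained by some $\beta\in V^B$.*
2. *For $e\in B$ and $\alpha,\beta\in V^B$, exactly one element equals $\alpha$ on $e$ and $\beta$ off $e$.*
3. *If $[\![\alpha\ne\emptyset]\!]=1$, then the members of $\alpha$, meaning those $\beta$ with $[\![\beta\in\alpha]\!]=1$, form a family.*

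The proof is in Appendix C. We say that $\theta$ holds *on* $e$ if $[\![\theta]\!]\ge e$, and omit "on $e$" when $e=1$. A statement about random elements holds almost surely if its truth value has expected measure one.

The next lemma uses the finiteness of the parameter sets to rule out indefinite improvement.

**Lemma 6.** *Let $e\ne0$, let $\mathcal R$ be a nonempty family, and let $x$ be random. Let $c(r,x)$, for $r\in\mathcal R$, be an internal map into the nonnegative integers of $V^B$. Then there are $r_1,r_2\in\mathcal R$ for which no $r\in\mathcal R$ satisfies*
$$c(r,x)<\min\{c(r_1,x),c(r_2,x)\}\quad\text{on }e,\text{ almost surely.}\tag{2}$$

*Proof.* Suppose that every pair has such an $r=r(r_1,r_2)$, chosen internally by (U1). Let $b_n$ represent the internal function
$$b(r,r')=\mathbb E\,\big|e\,[\![c(r,x)<c(r',x)]\!]\big|.$$
The finite zero-sum game with payoff $b_n(r,r')-b_n(r',r)$ is antisymmetric. By the minimax theorem, there is a distribution for $r'$ against which every $r$ has expected payoff at most zero.

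Draw $r_1,r_2,r_3$ independently from this distribution, and play $r(r_1,r_2)$ against $r_3$. By (2), we have $c(r,x)<c(r_3,x)$ on $e$, except possibly where $c(r_3,x)$ is the strict minimum of the three values $c(r_i,x)$. By symmetry, this exceptional part of $e$ has expected measure at most $|e|/3$. The limiting payoff is therefore at least $|e|/3>0$, a contradiction. ∎

In Appendix C we deduce the following theorem from Lemma 6.

**Theorem 7 (Finiteness).** *There is a finite field $K\in V^B$ whose members are in bijection with $F$. The bijection is internal in both directions and preserves sums, products, and the set on which two elements are equal.*

Identify $F$ with the members of $K$, and now let $q=\#K\in V^B$.

**Lemma 8.** *For every ordinary integer $Q$, we have $q>Q$. If $T\subseteq K$ satisfies $(\#T)^3\le q^2$, then $x\notin T$ and $y\notin T$ almost surely.*

*Proof.* Let $T\subseteq K$ be nonempty, and suppose that $(\#T)^k\le q^j$ on $e$, where $j<k$ are ordinary integers. Put
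$$S(T,e)=\{u\in F:u\in T\text{ on }e\}.$$
This is a family, since any $u\in F$ can be replaced by a fixed member of $T$ wherever the condition fails.

By Theorem 5, there is a map $\iota:T^k\to K^j$ that is injective on $e$. The map $\mathbf u\mapsto(e\,\iota(\mathbf u),(1+e)\mathbf u)$ preserves distances and sends $S(T,e)^k$ into $(eF)^j\times((1+e)F)^k$. Part 2 of Theorem 4 gives
$$\dim S(T,e)\le1-(1-j/k)|e|.\tag{3}$$

First take $e=[\![q\le Q]\!]$, $T=K\setminus\{0\}$, and $j=k-1$, with $k$ so large that $(1-1/Q)^k\le1/Q$. Since $x\in S(T,e)$ a.s., nets of this family give arbitrarily accurate estimates of $x$ with entropy at most $1-|e|/k$. Part 3 of Theorem 4 forces $e=0$.

We may now take $T=\{0,1\}$, $e=1$, $j=1$, and any $k$ in (3). This gives $\dim B=0$.

Finally, let $(\#T)^3\le q^2$, where we may assume that $T$ is nonempty. Put $\beta=\mathbb E\,|[\![x\in T]\!]|$. Describe $[\![x\in T]\!]$ by a point $e$ of an $\epsilon$-net of $B$. Then $x$ is within $\epsilon$ of $S(T,e)$, and so within $2\epsilon$ of a point $\hat x$ in an $\epsilon$-net of that family. By (3) and (U1),
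$$\mathsf H(\hat x)\le1-(\beta-\epsilon)/3.$$
Letting $\epsilon\to0$ in part 3 of Theorem 4 gives $\beta=0$. The same proof applies to $y$. ∎

*Proof of Theorem 1, part 2.* A *ranking* is a bijection $r:K\to\{1,\dots,q\}$ in $V^B$. The rankings form a family. For $v\in F$, let $r_v$ be the ranking that moves all $u$ with $\operatorname{Tr}(uv)=0$ to the front and otherwise keeps the order of $r$.

We claim that for every $r$ there is $v\in F$ with
$$r_v(x)\le\tfrac23\,r(x)\quad\text{almost surely.}\tag{4}$$
For $u\in F$, define $I_u=\{u':r(u')\le r(u)\}$ and
$$T_u=\Big\{v:\Big|\sum_{u'\in I_u}(-1)^{\operatorname{Tr}(u'v)}\Big|>\tfrac13\,r(u)\Big\}.$$
By Parseval's identity, the squares of these sums add up, over all $v$, to $q\,r(u)$. Hence $\#T_u\le9q/r(u)$. This is a fact about finite fields, so it holds in $V^B$.

Let $T'_u$ equal $T_u$ where $r(u)>\sqrt q$, and let it be empty elsewhere. Then $\#T'_u\le9\sqrt q$. Lemma 8 shows that $r(x)>\sqrt q$ a.s., and that $y\notin T'_u$ a.s. for each fixed $u$. Since $x$ and $y$ are independent, averaging over $u=x$ gives $y\notin T_x$ a.s.

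Also $\operatorname{Tr}(xy)=\operatorname{Tr}(z^2+z)=0$ a.s. Therefore, almost surely,
$$r_y(x)=\#\{u'\in I_x:\operatorname{Tr}(u'y)=0\}\le\tfrac23\,r(x).$$
Using independence again, some fixed value $v$ of $y$ satisfies (4).

Now let $r_1,r_2$ be any two rankings. Ordering $K$ by $\min\{r_1,r_2\}$ gives a ranking that is everywhere at most $2\min\{r_1,r_2\}$. Applying (4) twice gives a ranking $r$ with
$$r(x)\le\tfrac89\min\{r_1(x),r_2(x)\}\quad\text{almost surely.}$$
This contradicts Lemma 6 with $e=1$ and $c(r,x)=r(x)$. Hence $C(\mathcal N)<1$. ∎

## V. Conclusion

In a fixed network of noiseless links, a total cooperation cost of one bit can bring a benefit that grows linearly with the blocklength. The example works because a code for this network must behave like finite field arithmetic, and independent sources of nearly full entropy cannot always have a product of trace zero.

The network is very large, and our compactness argument gives no numerical bound on $1-C(\mathcal N)$. Finding a small example and an explicit gap remains open.

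## Appendix A: The Rank Function of a Code

We say that $D$ *yields* $D'$ if $\mathsf H(D'|D)=0$.

**Controls.** A value $\xi$ of $X_A=(X_i)_{i\in A}$ is *typical* if (1) remains true conditioned on $X_A=\xi$. By averaging, a random value is a.s. typical. So is a random extension of a typical value to further inputs.

A *control* is a pair $(p,\xi)$. Here $p$ is a nonconstant polynomial of degree at most two, its support $A$ has at most four elements, and $\xi$ is a typical value of $X_A$. It stands for multiplication by $p$. A further symbol $\varphi$, with empty support, stands for squaring. Let $\mathcal F$ be the free associative $\mathbb F_2$-algebra generated by all controls and $\varphi$.

**Coordinates.** *Coordinates* are independent random variables $R_t$. Each has a *color* $c(t)\in\{1,\dots,m\}$ and is distributed as $X_{c(t)}$. A *vector* is a formal left $\mathcal F$-linear combination of coordinates. The *short vectors* are
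$$R_i,\qquad R_i+R_j,\qquad R_i+R_j+R_k,\qquad R_j+aR_i,$$
where $a$ is a generator and the colors are distinct and outside the support of $a$.

A short vector $v$ corresponds to a polynomial signal. For the last form, this is $X_{c(j)}+pX_{c(i)}$ if $a=(p,\xi)$, and $X_{c(j)}+X_{c(i)}^2$ if $a=\varphi$. Let $[v]$ be the function $f$ of that signal, evaluated at the coordinates and at $\xi$. We have the following local rule.

**(L)** Suppose that short vectors $v,v_1,\dots,v_k$ use at most one generator, and that their coordinates have distinct colors outside its support. If $v$ is in the span of the $v_i$, then $[v_1],\dots,[v_k]$ yield $[v]$.

Indeed, each generator acts additively on $\mathbb F_{2^n}$. So the corresponding signals, together with the inputs in the support of the generator, form a dependence, and typicality applies.

**Circuits.** Start with finitely many *base* coordinates. A *gate* introduces a new coordinate $R_t$ and a short vector $R_t+v$, where $v$ is $0$, $R_i$, $R_i+R_j$, or $aR_i$ in earlier coordinates. Its *row* is $[R_t+v]$. The *value* of $R_t$ is the vector obtained by expanding $v$ recursively in the base coordinates. A *circuit* is a finite sequence of gates, and $G$ denotes its tuple of rows. Since copy gates can change colors, every vector is the value of a coordinate in some circuit.

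By (L), a row and the earlier coordinates yield the new coordinate. A row has $\mathsf H\le1$, so
$$\mathsf H(\text{row})=\mathsf H(\text{row}\mid\text{earlier coordinates})=1.\tag{5}$$
Thus conditioning on later rows changes no conditional entropy among functions of earlier coordinates.

**Lemma 9.** *If the value of $R_t$ is in the span of the values of $R_{t_1},\dots,R_{t_k}$, then $G,R_{t_1},\dots,R_{t_k}$ yield $R_t$.*

*Proof.* Only finitely many generators are involved. Extend the circuit by countably many gates, so that every possible gate in these generators is applied to all coordinates, with every possible output color. Call a short vector $v$ *known* if finitely many rows yield $[v]$. By (5), we may use finitely many additional rows in proving the lemma.

Join two coordinates if their sum is a known short vector. By (L), a path on three distinct colors closes to a triangle.

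Any two connected coordinates have a common neighbor. To see this, follow a path $R_0,R_1,\dots$ and suppose that $S$ is adjacent to $R_0$ and $R_j$. Take a copy of $S$ whose color differs from those of $S,R_0,R_j,R_{j+1}$. It is adjacent to $R_0$ and $R_j$, and hence to $R_{j+1}$.

Consequently, connected coordinates of different colors are adjacent. Every component contains every color. A known vector remains known if its coordinates are replaced by connected ones and the result is short: pass through representatives of unused colors, and apply (L) twice.

Define zero, addition, and the action of each generator on components by the known vectors $R_t$, $R_t+R_i+R_j$, and $R_t+aR_i$. The results exist because all gates are present. They are unique by (L), applied to representatives of distinct colors. In the same way, (L) shows that the components form an abelian group of exponent two on which each generator acts additively. Each check uses at most eight coordinates.

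The components therefore form a module, and the component of a coordinate is a linear function of its value. Finally, consider the components whose coordinates are yielded by $R_{t_1},\dots,R_{t_k}$ and finitely many rows. By (L) they form a submodule, which must contain the component of $R_t$. ∎

**Rank.** Let $N$ be a finitely generated module of vectors in the base coordinates. Choose a circuit with output coordinates whose values generate $N$, and set
$$\rho(N)=\mathsf H(\text{outputs}\mid G).$$
By Lemma 9 and (5), $\rho$ is well defined, monotone, and submodular. It is additive for modules on disjoint sets of coordinates. If $N$ is generated by short vectors $v_i$, then $\rho(N)=\mathsf H([v_1],[v_2],\dots)$. This is because, given the rows computing $v_i$, the output and $[v_i]$ yield each other by (L).

Suppose that $M$ is generated by $R'_j+v_j$ for $1\le j\le l$, and that neither $N$ nor any $v_j$ involves the coordinates $R'_1,\dots,R'_l$. Then
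$$\rho(M+N)=l+\rho(N).\tag{6}$$
The upper bound is subadditivity. The lower bound follows from submodularity, by enlarging $N$ to the span of all the other coordinates.

For a matrix $U$ over $\mathcal F$, put $\operatorname{rk}U=\rho(U\mathbf R)$, where $\mathbf R$ is a column of distinct coordinates. Taking $M$ to be generated by $\mathbf R'+U'\mathbf R$ in (6) gives
$$l+\rho(UU'\mathbf R)=\rho(M+U\mathbf R')\le l+\rho(U\mathbf R').$$
With $U'=I$, this shows that the choice of coordinates is immaterial. We obtain the axioms of a *Sylvester rank function*:
$$\begin{gathered}\operatorname{rk}0=0,\qquad\operatorname{rk}1=1,\qquad\operatorname{rk}(UU')\le\min\{\operatorname{rk}U,\operatorname{rk}U'\},\\ \operatorname{rk}\begin{pmatrix}U&*\\0&U'\end{pmatrix}\ge\operatorname{rk}U+\operatorname{rk}U',\ \text{ with equality if }*=0.\end{gathered}\tag{7}$$
The last inequality follows from submodularity, by conditioning on the second block of coordinates. These axioms imply subadditivity and Sylvester's inequality $\operatorname{rk}(UU')\ge\operatorname{rk}U+\operatorname{rk}U'-l$, where $U$ has $l$ columns.

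Write $a\approx b$ if $\operatorname{rk}(a+b)=0$. This is a ring congruence. For generators $a$ and $b$, (6) shows that
$$a\approx b\iff[R_j+aR_i]\text{ and }[R_j+bR_i]\text{ yield each other.}\tag{8}$$
The rank of a fixed matrix expression is an internal function of the values of its controls, since it is computed by a fixed circuit.

**Relations.** We need three consequences of the design of the network.

- **(R1)** Consider a sum of at most four monomials, of degree at most three, in $\varphi$ and controls. Suppose that the controls are restrictions of one typical tuple on at most four inputs. If the sum is the zero operator on $\mathbb F_{2^n}$ at every point of every $\Omega_n$, then it has rank zero.

  To see this, apply the sum to one base coordinate, using a circuit with at most 16 coordinates of distinct colors outside those inputs. In the field, the output coordinate is a function of the rows and the controls. This is a dependence.

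- **(R2)** Both $\varphi$ and every control $(X_i,\xi)$ have rank one. Squaring and multiplication by a nonzero element are injective, so $R_j$ and $[R_j+aR_k]$ yield $R_k$ for these generators.

- **(R3)** Controls $(p,\xi)$ and $(p,\xi')$ with $f_p(\xi)=f_p(\xi')$ are congruent. Their rows in (8) each yield, and are yielded by, the variable of the signal $(p,c(i),c(j))$. That variable depends on $\xi$ only through $f_p(\xi)$.

**Encodings.** Each coordinate gives a random control $\bar R_t=(X_{c(t)},R_t)$. An *operator* is a fixed noncommutative polynomial in random controls. We say that $D$ *fixes* an operator if two conditionally independent samples of it, given $D$, are a.s. congruent. This property is preserved by enlarging $D$, and by taking sums and products of operators.

Let $\mathcal C\subseteq\mathcal F$ be the unital subalgebra generated by the controls with $p\in\{X_1,X_2,Z\}$. For $u_j\in\mathcal C$, an *encoding* of $\sum_j u_jR_j$ is the pair $E=(G,\text{output})$ of a circuit computing it, built with fresh coordinates and these controls. By (5) and (6),
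$$\mathsf H(E\mid R_j,\ j\in J)=\#G+\operatorname{rk}(u_j:j\notin J),\tag{9}$$
where the matrix on the right is a row.

Moreover, *$E$ fixes $\sum_j u_j\bar R_j$.* Indeed, the polynomial and arguments of each row form a random control $g$. For the gate $R_t+aR_i$, (R1) gives $\bar R_t\approx g+a\bar R_i$ a.s., and the other gates are similar. By induction, $\sum_j u_j\bar R_j$ is congruent to the output control plus a $\mathcal C$-linear combination of row controls. By (R3), $E$ fixes all of these.

## Appendix B: Proof of Theorem 4

We first show that the operator of an input reveals all of its entropy. The proof uses the fact that squaring is injective but has zero derivative.

**Lemma 10.** *Let $w$ be a coordinate of color 1, 2, or 3. If $D$ fixes $\bar w$, then $D$ yields $w$.*

*Proof.* For each color $c$, let $\eta_c$ be the supremum of $\mathsf H(w|D)$ over all $D$ that fix $\bar w$.

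Suppose that $T$ is independent of $w$, that the controls in an operator $a$ are functions of $T$, and that both $D$ and $D'$ fix $\bar w+a$. Then
$$\mathsf I(D;D')\ge1-\eta_c.\tag{10}$$
To see this, resample $D'$ and the operator given $D$, and call the new description $D''$. The resampled operator is congruent to the original one, so $D''$ fixes $\bar w+a$. Hence $(D'',T)$ fixes $\bar w$, and
$$\mathsf I(D;D')=\mathsf I(D;D'')\ge\mathsf I(w;D''|T)\ge1-\eta_c.$$

Take three independent pairs $(w_i,w'_i)$ of colors $i=1,2,3$, with $\bar w_i\approx\bar w'_i$ a.s. By resampling given a nearly optimal $D$, we can make $\mathsf H(w_i|w'_i)$ arbitrarily close to $\eta_i$. Put $\sigma_{ij}=[w_i+w_j]$. Both $\sigma_{ij}$ and $\mathbf w'$ fix $\bar w_i+\bar w_j$, so (10) gives
$$\mathsf H(\sigma_{12}|\mathbf w')\le\eta_2,\qquad\mathsf H(\sigma_{13}|\mathbf w')\le\eta_3.\tag{11}$$

For each unordered pair $\{i,j\}$, take fresh coordinates $S_{ij},T_{ij},T_{ji}$, using nine new colors in all. Let $\Lambda$ consist of the nine variables
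$$[T_{ij}+\bar w'_iw_j],\qquad[T_{ji}+\bar w'_jw_i],\qquad[S_{ij}+T_{ij}+T_{ji}].$$
Given $(\mathbf w,\mathbf w')$, they yield the nine fresh coordinates. Therefore $\mathsf I(\Lambda;\mathbf w,\mathbf w')=0$.

Condition on $(\Lambda,\mathbf w')$, and let
$$\pi_{ij}=[S_{ij}+\bar w_iw_j]=[S_{ij}+\bar w_jw_i].$$
The two expressions are the same signal. By (L), $w_i$ yields $T_{ji}$ and then $[S_{ij}+\bar w'_iw_j]$. By (8), it then yields $\pi_{ij}$. In each step the controls are independent of the coordinates used, so these rules apply. Symmetrically, $w_j$ yields $\pi_{ij}$. Since $\mathsf I(w_i;w_j|\Lambda,\mathbf w')=0$, it follows that $(\Lambda,\mathbf w')$ alone yields $\pi_{ij}$.

Now add $\sigma_{12}$ and $\sigma_{13}$, which yield $\sigma_{23}$. For $\{i,j,k\}=\{1,2,3\}$, the variable $\sigma_{jk}$ and the two rows with control $\bar w'_i$ yield $[T_{ij}+T_{ik}]$. Summing with the remaining rows yields $[S_{12}+S_{23}+S_{13}]$. The identity
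$$X_1^2=(X_1+X_2)(X_1+X_3)+X_1X_2+X_2X_3+X_1X_3$$
gives dependences by which this variable, the $\pi_{ij}$, and the $\sigma_{ij}$ yield $\mathbf w$. Hence
$$\mathsf H(\mathbf w|\mathbf w')=\mathsf H(\mathbf w|\Lambda,\mathbf w')\le\mathsf H(\sigma_{12},\sigma_{13}|\mathbf w').$$
With (11), this gives $\eta_1+\eta_2+\eta_3\le\eta_2+\eta_3$. Thus $\eta_1=0$. Permuting the colors completes the proof. ∎

Apply (U1) to the internal set of all couplings of two copies of an input. Lemma 10 then takes a quantitative form: for every $\gamma>0$ there is $\epsilon(\gamma)\in(0,1)$ such that
$$\mathbb E\operatorname{rk}(\bar w+\bar w')\le\epsilon(\gamma)\quad\Longrightarrow\quad\mathsf H(w|w')\le\gamma.\tag{12}$$

**Lemma 11.** *The ring $\mathcal A=\mathcal C/\!\approx$ is commutative, and $\operatorname{rk}a^2=\operatorname{rk}a$ for all $a\in\mathcal A$.*

*Proof.* Let $w$ have color 3, and suppose that $D$ fixes $c\bar w$, where $c\in\mathcal C$. We first show that
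$$\operatorname{rk}c\le\mathsf I(w;D).\tag{13}$$
Take a fresh $w_1$ of color 3 and an encoding $E$ of $w_1+cw$. Both $E$ and $(w_1,D)$ fix $\bar w_1+c\bar w$. By (10) and (9),
$$\mathsf I(E;w_1,D)\ge1=\mathsf I(E;w_1,w,D).$$
Thus $\mathsf I(E;w|w_1,D)=0$, and $\operatorname{rk}c=\mathsf I(E;w|w_1)\le\mathsf I(w;D)$.

For $a,b\in\mathcal C$, let $D$ be an encoding of $w_2+aw$, with $w_2$ another fresh coordinate of color 3. By (9), $\mathsf I(w;D)=0$. By (R1), $b$ commutes a.s. with $\bar w_2$ and $\bar w$ modulo $\approx$. So $D$ fixes the commutator of $b$ with $\bar w_2+a\bar w$, which is $(ab+ba)\bar w$. Now (13) gives $ab\approx ba$.

By (R1), $\varphi a\approx a^2\varphi$ for each generator of $\mathcal C$. Commutativity extends this to all $a\in\mathcal C$. Since $\varphi$ has rank one,
$$\operatorname{rk}a\le\operatorname{rk}(\varphi a)\le\operatorname{rk}a^2\le\operatorname{rk}a.\qquad∎$$

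Give $\operatorname{Spec}\mathcal A$ its compact constructible topology. For a prime $\mathfrak p$, let $k(\mathfrak p)$ be the fraction field of $\mathcal A/\mathfrak p$.

**Lemma 12.** *There is a Radon probability measure $\lambda$ on $\operatorname{Spec}\mathcal A$ such that $\operatorname{rk}U=\int\operatorname{rank}_{k(\mathfrak p)}U\,d\lambda$ for every matrix $U$ over $\mathcal A$.*

*Proof.* The functions $r$ on matrices over $\mathcal A$ that satisfy (7) and $r(a^2)=r(a)$ form a compact convex set. Write a semicolon for vertical stacking. For such an $r$, any $a\in\mathcal A$, and any $k\times l$ matrix $U$, we claim that
$$r(U)+l\,r(a)=r(U;aI)+r(aU).\tag{14}$$
Consider the matrices
$$\begin{pmatrix}U&0\\aI&aI\\0&aU\end{pmatrix},\qquad\begin{pmatrix}aU&U\\a^2I&aI\\aU&0\end{pmatrix}.$$
In the first, the last block row is a combination of the others. A column operation then shows that its rank is $r(U)+l\,r(a)$. Its block triangular form gives "$\ge$" in (14).

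The top two block rows of the second matrix equal $(U;aI)(aI\ \ I)$, so its rank is at most the right side of (14). Its row span contains $(a^2I\ \ aI)$ and $(0\ \ U)$, which gives "$\le$".

Put $r_1(U)=r(aU)$ and $r_0=r-r_1$. By (14) and its transpose,
$$r_0(U)=r(U;aI)-l\,r(a)=r(U\ \ aI)-k\,r(a).$$
These formulas show that $r_0$, like $r_1$, satisfies (7) apart from the normalization. Each satisfies $r_i(b^2)\le r_i(b)$, with equality because equality holds for their sum.

If $0<r(a)<1$, then normalizing $r_0$ and $r_1$ writes $r$ as a proper convex combination of functions taking the values 0 and 1 at $a$. An extreme point therefore has $r(a)\in\{0,1\}$ for all $a$.

For an extreme point, Sylvester's inequality shows that $\mathfrak p=\{a:r(a)=0\}$ is prime, and that multiplying a row by an element outside $\mathfrak p$ preserves $r$. Gaussian elimination gives $r=\operatorname{rank}_{k(\mathfrak p)}$.

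By the Krein–Milman theorem, $\operatorname{rk}$ is a limit of convex combinations of these ranks. They depend continuously on $\mathfrak p$, so a weak limit of the mixing measures is the required $\lambda$. ∎

Regard each $a\in\mathcal A$ as the function $\mathfrak p\mapsto a\in k(\mathfrak p)$, so that $|a|=\operatorname{rk}a$. Let $F_0$ consist of the values of terms at these functions, modulo null sets, and let $F$ be its metric completion. A Cauchy sequence has a subsequence that is eventually constant at almost every point, and the constructible sets are dense in the measure algebra. Hence $F$ is a measured ring.

Any finitely many terms are simultaneously fractions on the pieces of a finite partition into sets
$$\{b_1=\dots=b_k=0,\ a\ne0\},\tag{15}$$
with denominator $a$ on the displayed piece. This piece has measure $\operatorname{rk}(a,\mathbf b)-\operatorname{rk}(\mathbf b)$. The partition can be chosen formally, before values are substituted. Thus $|\tau|$ is an internal function of the controls for every term $\tau$.

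Fix an internal set $\mathcal X=\prod\mathcal X_n$ of typical values of $X_1$ with probability tending to one. We identify these values with their images in $F$, and ignore the vanishing probability outside $\mathcal X$.

**Lemma 13.** *For $u_1,\dots,u_l\in F_0$ and an indicator $e\in F_0$, the family $\{e\sum_ju_jx_j:x_j\in\mathcal X\}$ has dimension at most $|e|$.*

*Proof.* First let $u_j,b_i\in\mathcal A$, and restrict $\sum_ju_jx_j$ to the set $\{\mathbf b=0\}$. Let $\mathbf x$ be uniform on a separated set of parameters for this family.

Take fresh coordinates $R_j$ of color 3 and $N_i$ of color 1. Let $E$ encode $\sum_j u_jR_j+\sum_i b_iN_i$. Let $D$ consist of $E$ and the variables $f_{X_1+X_3}(x_j,R_j)$. Given $\mathbf x$, the latter yield the $R_j$. By (9),
$$\mathsf H(D)\le l+\#G+\operatorname{rk}(\mathbf u,\mathbf b),\qquad\mathsf H(D|\mathbf x)\ge l+\#G+\operatorname{rk}(\mathbf b).$$
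Therefore $\mathsf I(\mathbf x;D)\le\lambda\{\mathbf b=0,\ \mathbf u\ne0\}$.

By (R1) and (R3), $D$ fixes $\sum_ju_j\bar x_j+\sum_ib_i\bar N_i$. So two conditional samples of $\sum_j u_jx_j$ given $D$ agree a.s. on $\{\mathbf b=0\}$. By separation, the two samples of $\mathbf x$ coincide with probability tending to one. Fano's inequality gives $\mathsf H(\mathbf x|D)=0$. The restricted family thus has dimension at most $\lambda\{\mathbf b=0,\ \mathbf u\ne0\}$.

In general, split $e$ into pieces (15) on which $u_j=a_j/a$. Apply the preceding bound with coefficients $aa_j$. This multiplies the sum by the nonzero element $a^2$ on the piece, and makes it zero on the rest of $\{\mathbf b=0\}$. So each piece contributes at most its measure to the dimension. ∎

**Quotients of differences.** Fix $u\in F_0$, and let $v,w$ be independent copies of $X_1$. By Lemma 13 and (U1), there is a description $D$ of $v+uw$, obtained from increasingly fine nets, with $\mathsf H(D)\le1$ and the following property. If $(v',w')$ is resampled given $D$, then
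$$u(w+w')=v+v'\quad\text{almost surely.}\tag{16}$$
The pair $(D,w)$ fixes $\bar v$, so it yields $v$ by Lemma 10. Hence $\mathsf I(w;D)=0$ and $\mathsf I(w;w')=0$.

Fix $\gamma>0$, and let $\epsilon=\epsilon(\gamma)$ be as in (12). For every indicator $e\in F_0$,
$$\mathbb E|e(w+w')|\ge\tfrac\epsilon4(|e|-\gamma).\tag{17}$$
Otherwise $|e|>\gamma$ and the left side is less than $\epsilon/4$. Let $D'$ consist of $w'$ and a net point within $\epsilon/4$ of $(1+e)w$. By Lemma 13, $\mathsf H(w|D')\ge|e|>\gamma$. But $D'$ estimates $w$ with expected error at most $\epsilon/2$, so resampling given $D'$ contradicts (12).

Take $s$ independent copies of the quadruple $(v,w,v',w')$. Let $e_j$ indicate the set where $w_i=w'_i$ for all $i\le j$, with $e_0=1$. By (17),
$$\mathbb E|e_{j+1}|-\gamma\le(1-\epsilon/4)(\mathbb E|e_j|-\gamma).$$
Thus $\mathbb E|e_s|\le2\gamma$ for some $s$ that depends on $\gamma$ but *not on $u$*. By (16), the term
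$$\tau_s=\sum_{j=1}^se_{j-1}(w_j+w'_j)^+(v_j+v'_j)$$
equals $u$ off $e_s$, almost surely. Therefore
$$\mathbb E|u+\tau_s|\le2\gamma.\tag{18}$$

**Finite approximability.** By (18), for every $k$ there is $s(k)$ such that each element of $F$ lies within $2^{-k}$ of $\tau_{s(k)}(\mathcal X^{4s(k)})$.

Let $F_n$ be the finite set of chains $(p_1,\dots,p_\ell)$ with $1\le\ell\le n$ and $p_k\in\mathcal X_n^{4s(k)}$, such that the blocklength-$n$ distance between $\tau_{s(k)}(p_k)$ and $\tau_{s(k+1)}(p_{k+1})$ is at most $2^{2-k}$ for each $k<\ell$. A sequence of chains represents its limit in $F$, or its last entry if the length stays bounded.

Every element of $F$ is represented. Choose approximations for all $k$, and at each $n$ keep the longest admissible initial chain.

Truncating a chain after $k$ entries changes the represented element by at most $2^{3-k}$. Changing the arguments of a term on a set changes its value only on that set. By (U2), $|\tau|$ is therefore internal for every term in chains and controls. So $F$ is finitely approximable, and controls have internally chosen representatives in $\prod F_n$.

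**Parts 1 and 3 of Theorem 4.** Let $x,y,z$ be the random controls for $X_1,X_2,Z$, at one random input. Then $x$ and $y$ are independent, and part 1 follows from (R1) and (R2).

If $\mathbb E|x+\hat x|\le\epsilon(\gamma)/2$, resample $X_1$ given $\hat x$ and apply (12). This gives $\mathsf H(X_1|\hat x)\le\gamma$, so $\mathsf H(\hat x)\ge1-\gamma$. The same argument applies to $y$.

**Part 2 of Theorem 4.** Take an $\epsilon_0$-separated family in $eF$. Approximate its members within $\epsilon_0/8$ by values of one term $\tau_{s_0}$. In particular, it has $2^{O(n)}$ members. Let $u$ be uniform on these approximants.

For $\gamma\le\epsilon_0/4$, choose an indicator $e'\in F_0$ within $\gamma$ of $e$. The elements $e'u$ are $\epsilon_0/2$-separated. Given $u$, draw quadruples satisfying (18), choosing their distributions internally by (U1). Let $T=(w_j,w'_j)_{j\le s}$. Since $\mathsf H(T|u)=2s$, we have $\mathsf I(u;T)=0$.

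For fixed $T$, the element $e'\tau_s$ is a linear form in the $v_j$ and $v'_j$. By Lemma 13, it is within $\gamma$ of a net point $D$ with $\mathsf H(D|T)\le|e'|$. The pair $(T,D)$ estimates $e'u$ with expected error at most $3\gamma$, so it identifies $u$ with error probability $O(\gamma/\epsilon_0)$. Fano's inequality gives
$$\big(1-O(\gamma/\epsilon_0)\big)\mathsf H(u)\le\mathsf I(u;T,D)\le|e|+\gamma.$$
Letting $\gamma\to0$ completes the proof. ∎

## Appendix C: Proofs of Theorems 5 and 7

Let $F_n$ be the finite parameter sets of $F$.

**Lists.** Consider sequences of maps $g_n$ from the subsets of $V$ to $F_n$, where $g_n(S)$ depends only on $S\cap A_n$ for some finite set $A_n$. Such a sequence assigns an element $g(S)\in F$ to every internal set $S$. We call $g$ a *list*, supported on $A$, if
$$g(S\triangle S')=g(S)+g(S')\quad\text{for all }S,S'.$$
The lists form an $F$-module $L$. They can be restricted, by $g|_S(S')=g(S\cap S')$, and pushed forward along internal maps, by $\pi_*g(S)=g(\pi^{-1}S)$. Lists on $V^k$ are defined through a bijection with $V$.

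**Lemma 14.** *There is an internal map that sends every such sequence to a list and leaves every list unchanged. Hence $L$ is internally parametrized, and the lists supported on a given $A$ form a family.*

*Proof.* Let $Y,Y'$ be independent uniform subsets of $A$. For $e\in B$, put
$$d(e)=\mathbb E\,\big|e\big(g(Y)+g(Y')+g(Y\triangle Y')\big)\big|.$$
Choose $e$ to maximize $|e|-7d(e)$. Since $d$ is additive, every $e'\le e$ satisfies $7d(e')\le|e'|$.

Let $\xi_S(Y)=g(S\triangle Y)+g(Y)$, and choose $g'(S)\in F$ to minimize $\mathbb E|\xi_S(Y)+g'(S)|$. A competitor may be substituted on any $e'\in B$, so $g'(S)$ is also optimal on each $e'$. Comparing it with an independent sample gives
$$\mathbb E|e'(\xi_S(Y)+g'(S))|\le\mathbb E|e'(\xi_S(Y)+\xi_S(Y'))|\le2d(e').\tag{19}$$
For the last inequality, apply the definition of $d$ to the uniform pairs $(S\triangle Y,Y')$ and $(Y,S\triangle Y')$.

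Let $e'$ be the part of $e$ where $g'(S)+g'(S')\ne g'(S\triangle S')$. We have the identity
$$\xi_S(Y)+\xi_{S'}(S\triangle Y)=\xi_{S\triangle S'}(Y).$$
Three applications of (19) give $|e'|\le6d(e')\le\frac67|e'|$, so $e'=0$. Hence $eg'$ is a list.

All choices are internal by (U1). If $g$ is already a list, then $e=1$ and $g'=g$. ∎

**Truth values.** A *predicate* is an internal $B$-valued map $P$ on a product of copies of $F$ and $L$ that is local: if $e\mathbf a=e\mathbf b$, then $eP(\mathbf a)=eP(\mathbf b)$. Equalities between terms in ring elements and values $g(S)$ are predicates.

Suppose that an expression $t(S,S')$ in lists is additive in each of the sets $S$ and $S'$. Then "$t(S,S')=0$ for all $S,S'$" is also a predicate. Its value is the complement of the essential union $\sigma$ of the supports of the values of $t$.

To see that this is internal, note that a nonzero biadditive map over $\mathbb F_2$ is nonzero on at least a quarter of all pairs. Taking random sums from finitely many sets shows that, for any $e$, one value of $t$ covers at least a quarter of $e\sigma$. Hence $k$ suitable values cover $e\sigma$ up to measure $(3/4)^k$. By (U2), $|e\sigma|$ is internal. Finally, $\sigma$ is the maximizer of $2|e\sigma|-|e|$. The same argument applies to expressions in one set, so equality of lists is a predicate.

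Predicates are closed under Boolean operations. They are also closed under quantifiers. Indeed, choose $b$ to maximize $|P(\mathbf a,b)|$. Then $P(\mathbf a,b)\ge P(\mathbf a,b')$ for every $b'$, since otherwise replacing $b$ by $b'$ on the set where it does better would increase the measure.

Thus every first-order formula in these predicates has an internal truth value, and existential quantifiers have internally chosen witnesses.

For an ultrafilter $\mathfrak m$ of $B$, form the *stalk* by identifying objects that agree on some member of $\mathfrak m$. By induction on formulas, a formula holds in the stalk exactly when its value belongs to $\mathfrak m$. The stalk of $F$ is a field.

**Regular points.** A *point* is a list $\alpha$ with $\alpha(V)=1$ and $\alpha(S\cap S')=\alpha(S)\alpha(S')$. A list $w$ on a product is *governed* by $\alpha$ in a coordinate $\pi$ if
$$w(A\cap\pi^{-1}S)=\alpha(S)\,w(A)\quad\text{for all }A,S.$$
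We call a point $\alpha$ *regular* if, for every list $g$, exactly one list on $V^2$ is governed by $\alpha$ in the first coordinate and has second marginal $g$. We denote this list by $\alpha\otimes g$.

For a sequence $a$ in $V$, the constant point $\hat a$, with $\hat a(S)=1$ if $a\in S$ and $\hat a(S)=0$ otherwise, is regular.

**Lemma 15.** *If $\alpha$ and $\beta$ are regular, then so are $\alpha\otimes\beta$ and every pushforward $\pi_*\alpha$.*

*Proof.* By uniqueness, $\alpha\otimes g$ is $F$-linear in $g$ and commutes with restrictions of $g$. So if a point governs a coordinate of $g$, it governs that coordinate of $\alpha\otimes g$.

Next suppose that $w$ is governed by $\alpha$ in coordinate 1 and by any point $\beta$ in coordinate 2. For each $A$, the marginal of $w|_A$ on these two coordinates is governed by $\alpha$ and has second marginal $w(A)\beta$. It therefore equals $w(A)(\alpha\otimes\beta)$. This says that $\alpha\otimes\beta$ governs the pair of coordinates. Taking $w=\alpha\otimes\beta$ shows that $\alpha\otimes\beta$ is a point.

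If $\beta$ is regular, these observations show that $\alpha\otimes(\beta\otimes g)$ is governed by $\alpha\otimes\beta$. Any list so governed is governed by both $\alpha$ and $\beta$. Applying uniqueness twice proves that $\alpha\otimes\beta$ is regular.

Now let $\beta=\pi_*\alpha$. Pushing $\alpha\otimes g$ forward in the first coordinate proves existence for $\beta$. For uniqueness, let $w$ be governed by $\beta$ with second marginal $g$. Then $\alpha\otimes w$ is governed by $\alpha\otimes\beta$ in its first two coordinates. By uniqueness for $\alpha$, the point $\alpha\otimes\beta$ is the pushforward of $\alpha$ under $a\mapsto(a,\pi a)$, so it gives value 1 to the graph of $\pi$.

It follows that $\alpha\otimes w$ is the pushforward, under $(a,c)\mapsto(a,\pi a,c)$, of its marginal on coordinates 1 and 3. That marginal is $\alpha\otimes g$. Thus $g$ determines $w$. ∎

*Proof of Theorem 5.* Let $V^B$ be the set of regular points. Regularity is a first-order formula in our predicates. By locality and the existence of witnesses, it has value 1 exactly at the regular points. Keeping a list where it is regular, and replacing it by $\hat0$ elsewhere, is an internal retraction of $L$ onto $V^B$. The operation $\otimes$ is definable, and hence internal.

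A point on $V^k$ is governed by its marginals. So $\alpha_1\otimes\dots\otimes\alpha_k$ is the only point with the regular marginals $\alpha_1,\dots,\alpha_k$. For any internal relation $R$ on $V^k$, and in particular for the relation defined by a formula, put
$$[\![R(\alpha_1,\dots,\alpha_k)]\!]=(\alpha_1\otimes\dots\otimes\alpha_k)(R).$$
By uniqueness, this is consistent with permuting, repeating, and dropping variables, and with substituting pushforwards. It respects Boolean operations because points do. To attain an existential quantifier, choose a witness function $V^k\to V$ and push the joint point forward along it. The result is regular by Lemma 15. This proves part 1.

The value $[\![\alpha=\beta]\!]$ is the largest set on which the two lists agree. They agree on that set because the two marginals agree on the diagonal. Conversely, $e\alpha=e\beta$ gives $e(\alpha\otimes\beta)=e(\alpha\otimes\alpha)$, whose value on the diagonal is $e$. Part 2 now follows by taking $e\alpha+(1+e)\beta$.

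For part 3, let $\alpha$ be supported on $A$. Every member of $\alpha$ is supported on $\bigcup A$, which is finite at each blocklength. The lists with that support form a family by Lemma 14. They map internally onto the members of $\alpha$, by substituting a fixed member wherever regularity or membership fails. ∎

*Proof of Theorem 7.* We first establish induction. Let $N$ be a sequence of nonnegative integers. In every stalk, each nonempty subset $D$ of $\{0,\dots,\hat N\}$ that is definable from our predicates, with parameters, has a least element.

Otherwise this fails on some $e\ne0$. Let $\mathcal R$ consist of the integers $r\le\hat N$ in $V^B$ that belong to $D$ on $e$. This is a nonempty family, by the substitution used above. For any $r_1,r_2\in\mathcal R$, some $r\in\mathcal R$ is smaller than both on $e$. This contradicts Lemma 6 with $c(r,x)=r$. Reversing the order shows that $D$ also has a greatest element.

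Every such $D$ is itself an element of the stalk of $V^B$. Indeed, take the greatest $t\le\hat N+1$ for which $D\cap\{0,\dots,t-1\}$ is such an element. One can always adjoin an element to a finite set, so $t=\hat N+1$.

For a list $g$ and $\alpha\in V^B$, let $g\langle\alpha\rangle\in F$ be the value of $\alpha\otimes g$ on the diagonal. This evaluation is definable and $F$-linear in $g$, and it satisfies
$$g\langle\hat a\rangle=g(\{a\}),\qquad\beta\langle\alpha\rangle=[\![\alpha=\beta]\!].$$
Hence the list $g+(u+g\langle\beta\rangle)\beta$ takes the value $u$ at $\beta$ and agrees with $g$ elsewhere.

Take $N_n=\#F_n$. For every $g$, two of the values $g_n(\{0\}),\dots,g_n(\{N_n\})$ coincide. So in any stalk, no list is injective on $\{0,\dots,\hat N\}$.

In a given stalk, let $t\le\hat N$ be the greatest integer for which some list $g$ is injective on $\{0,\dots,t-1\}$. If a ring element were missing from its image, we could assign that value at $t$ and obtain a longer injection. Thus $g$ is a bijection from $\{0,\dots,t-1\}$ onto the stalk of $F$.

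The addition and multiplication tables transported by $g$ are definable. After numbering their entries by integers below $(\hat N+1)^3$, we see that they belong to the stalk of $V^B$. They satisfy the field axioms.

So the first-order statement that some list is an isomorphism from a finite field $K$ onto $F$ holds in every stalk, and therefore has truth value 1. Its witnesses give $K$ and the bijection. The inverse is internal because witnesses can be chosen internally. ∎
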